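\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[top=2.5cm, left=2cm, right=2cm, bottom=3cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fC}{\mathfrak{C}}
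\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ep}{\varepsilon}

\title{Residual finiteness of extensions of congruence subgroups
of $\SU(d,1)$ by free abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a congruence subgroup of $\SU(d,1)$ with cusps.
We prove that for $d\ge4$, every central extension of $\Gamma$ by $\Z$ is linear over $\Z$, and its quotient by $n\Z$ is residually finite for every $n$.
The same holds for every extension of $\Gamma$ by a lattice in an algebraic representation.
For $d=2$ and $d=3$ we obtain these conclusions for the central extension attached to any algebraic line bundle on the ball quotient.
The pre-images of $\Gamma$ in the covering groups of $\SU(d,1)$ correspond to the special case of the canonical class.
The proof shows that the extension classes become sums of cup products of classes of degree one on smaller congruence subgroups.
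\end{abstract}

\section{Introduction}

Fix an integer $d\ge2$ and an imaginary quadratic field $k$.
Let $\G$ be the special unitary group over $\Q$ of a Hermitian form over $k$ of signature $(d,1)$, and let $\Gamma\subset\G(\Q)$ be a congruence subgroup.
Thus $\Gamma$ is a lattice in $\SU(d,1)$ with cusps. We write $X_\Gamma$ for the corresponding ball quotient.
By an \emph{algebraic $\Gamma$-lattice} we shall mean a $\Gamma$-stable lattice $\Lambda$ in a representation of $\G$ defined over $\Q$; the simplest example is $\Z$ with the trivial action.
A class $\sigma\in H^2(\Gamma,\Lambda)$ determines an extension
\[
	1\to\Lambda\to\Gamma_\sigma\to\Gamma\to1,
\]
and for each positive integer $n$ we put $\Gamma_\sigma^{(n)}=\Gamma_\sigma/n\Lambda$.
This paper is about the residual finiteness of these groups.
The question is of interest for two reasons.
\begin{enumerate}
\item
In higher rank such extensions can fail to be residually finite \cite{deligne}.
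In rank one, a positive answer would have followed from residual finiteness of all hyperbolic groups, but a counterexample to that statement has now been announced \cite{openai}.
\item
If $\sigma$ is the Chern class of a line bundle on $X_\Gamma$, then $\Gamma_\sigma^{(n)}$ is residually finite exactly when the bundle has an $n$-th root on some finite unramified cover.
\end{enumerate}

For groups with cusps, earlier work has concentrated on one class $\sigma$, the class which defines the pre-image $\tilde\Gamma$ of $\Gamma$ in the universal cover of $\SU(d,1)$.
The quotient $\tilde\Gamma^{(n)}$ is then the pre-image in the connected $n$-fold cover.
The first examples were found by Stover and Toledo \cite{ST1}, and the general results are due to Hill.

\begin{theorem}[\cite{hill cusps}, \cite{hill picard}]
\label{thm:hill}
The groups $\tilde\Gamma$ and $\tilde\Gamma^{(n)}$ are residually finite provided that the inner cohomology $H^1_!(X_{\Gamma'},\C)$ is non-zero for some $\Gamma'$ commensurable with $\Gamma$.
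This condition holds when $d=2$.
\end{theorem}

For cocompact arithmetic lattices of the first kind, the same conclusion was proved in \cite{hill weight} and \cite{ST2}.
In the cocompact congruence case, Stover and Toledo \cite[Theorem 1.2]{ST2} also treat other classes in $H^2(\Gamma,\Z)$: all classes if $d\ge4$, those of type $(1,1)$ if $d=3$, and those in the span of the totally geodesic curves if $d=2$.

We shall call a class in $H^2(\Gamma,\Z)$ or $H^2(\Gamma,\C)$ \emph{algebraic} if, for some neat congruence subgroup $\Gamma'\subseteq\Gamma$, its image in $H^2(X_{\Gamma'},\C)$ is a linear combination of Chern classes of algebraic line bundles.
Our result is the following.

\begin{theorem}
\label{thm:main}
Let $\Gamma$ be a congruence subgroup of $\SU(d,1)$ with cusps, let $\Lambda$ be an algebraic $\Gamma$-lattice, and let $\sigma\in H^2(\Gamma,\Lambda)$.
Assume one of the following:
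\begin{enumerate}
\item[(a)] $d\ge4$;
\item[(b)] $d\in\{2,3\}$, $\Lambda=\Z$ and $\sigma$ is algebraic.
\end{enumerate}
Then $\Gamma_\sigma$ embeds in $\GL_N(\Z)$ for some $N$, and the groups $\Gamma_\sigma$ and $\Gamma_\sigma^{(n)}$ are all residually finite.
\end{theorem}

In case (a) there is no condition on $\sigma$. It need not vanish at the cusps, it need not have type $(1,1)$, and the extension need not be central.
In case (b) with $d=2$, the class need not come from totally geodesic curves.

\begin{corollary}
\label{cor}
Let $\Gamma$ be as above, and let $n$ be a positive integer.
\begin{enumerate}
\item
If $d\ge4$ and $n$ is coprime to the order of the torsion subgroup of $H^3(\Gamma,\Z)$, then every central extension of $\Gamma$ by $\Z/n\Z$ is residually finite.
\item
For any $d\ge2$, if $\Gamma$ is neat then every algebraic line bundle on $X_\Gamma$ has an $n$-th root on some finite \'etale cover.
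\item
The conclusion of \autoref{thm:hill} holds for every arithmetic subgroup with cusps, without the condition on inner cohomology.
\end{enumerate}
\end{corollary}

The theorem will be deduced from a statement about cohomology.
Let $M$ be a complex algebraic representation of $\G$.
We call a class in $H^2(\Gamma,M)$ \emph{decomposable} if it is a finite sum of classes $\beta_*(\phi\cup\psi)$, where $A$ and $B$ are algebraic representations, $\phi\in H^1(\Gamma,A)$, $\psi\in H^1(\Gamma,B)$, and $\beta:A\otimes B\to M$ is $\G$-equivariant.

\begin{theorem}
\label{thm:cup}
Let $\sigma\in H^2(\Gamma,M)$.
Assume that $d\ge4$, or that $M=\C$ and $\sigma$ is algebraic.
Then the restriction of $\sigma$ to some congruence subgroup is decomposable.
If $M=\C$ then one may take $A=B=\C$ in every term.
\end{theorem}

We add some comments on the hypotheses.
One would like to know whether every extension of every arithmetic subgroup by a finite group is residually finite, and we have not settled this.
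Our argument does not reach new classes on non-congruence subgroups, or classes with finite coefficients which have no integral lift, or non-algebraic classes when $d\le3$.
Some restriction is needed in \autoref{thm:cup} when $d=2$: as noted in \cite{hill cusps}, Eisenstein classes on a Picard modular surface are not sums of products of classes in $H^1(\Gamma,\C)$.

The outline of the proof comes from the compact case.
There, Bergeron, Millson and Moeglin \cite{BMM} showed that cohomology of low degree consists of theta lifts. An argument of Bergeron, given in \cite{ST2}, turns this into a statement about cup products.
(Non-compact orthogonal Shimura varieties are studied in \cite{BLMM}.)
The Hermitian form in \cite{BMM} is anisotropic, so those results do not apply here, and we must allow for residual representations.
We find a pole of the standard $L$-function by considering weights of Frobenius; this also handles local coefficients and arbitrary algebraic classes.
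We then pass from the pole to a theta integral by the method of Kudla and Rallis \cite{KR}, arranged so that cuspidality is not needed.

Section 2 contains the group theory which reduces \autoref{thm:main} to \autoref{thm:cup}.
Section 3 collects facts about cohomology and theta functions.
We find the pole in section 4 and the theta integral in section 5, and we complete the proofs in section 6.

\section{A group theoretical lemma}

For central extensions, the following criterion is essentially that of \cite{hill weight}, \cite{ST1} and \cite{ST2}.

\begin{lemma}
\label{lem:criterion}
Let $\sigma\in H^2(\Gamma,\Lambda)$, and suppose that the image of $\sigma$ in $H^2(\Gamma',\Lambda\otimes\C)$ is decomposable for some subgroup $\Gamma'$ of finite index.
Then $\Gamma_\sigma$ embeds in some $\GL_N(\Z)$, and each $\Gamma_\sigma^{(n)}$ is residually finite.
\end{lemma}

\begin{proof}
Both conclusions pass from a subgroup of finite index to the whole group, so we may take $\Gamma'=\Gamma$.
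Every complex representation of $\G$ is a summand of one defined over $\Q$, and $\beta_*(\phi\cup\psi)$ is trilinear in $\beta,\phi,\psi$.
Hence $\sigma$ is decomposable over $\Q$.
By taking direct sums, we may assume that there is only one term, with $A$, $B$, $\beta$, $\phi$, $\psi$ all rational.

Choose normalized cocycles, and use $\beta$ to regard $\phi$ as taking values in $\Hom(B,\Lambda_\Q)$.
There is a function $u:\Gamma\to\Lambda_\Q$ with $u(1)=0$ and
\[
	\sigma(g,h)=\phi(g)\,g\,\psi(h)+gu(h)-u(gh)+u(g).
\]
Write $\Gamma_\sigma$ as $\Lambda\times\Gamma$, with product $(x,g)(y,h)=(x+gy+\sigma(g,h),gh)$.
Then
\[
	\rho(x,g)=\begin{pmatrix} g&\phi(g)g&x+u(g)\\0&g&\psi(g)\\0&0&1\end{pmatrix}
\]
is a representation of $\Gamma_\sigma$ on $\Lambda_\Q\oplus B\oplus\Q$.
Choose a $\Gamma$-stable lattice $B_\Z$ in $B$, and conjugate $\rho$ by $\mathrm{diag}(D^2,D,1)$, where $D$ is a sufficiently divisible integer.
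As $\Gamma_\sigma$ is finitely generated, the new representation preserves $\Lambda\oplus B_\Z\oplus\Z$.
It sends $x\in\Lambda$ to the unipotent matrix with corner entry $D^2x$.
Its direct sum with a faithful integral representation of $\Gamma$ is therefore faithful.
Its reduction modulo $nD^2$ gives a finite quotient of $\Gamma_\sigma^{(n)}$ into which $\Lambda/n\Lambda$ injects.
Since $\Gamma$ is residually finite, so is $\Gamma_\sigma^{(n)}$.
\end{proof}

\section{Background material}

Let $V$ be the Hermitian space defining $\G$, and let $\UU$ be its unitary group.
We write $\A$ and $\A_f$ for the ad\`eles and finite ad\`eles of $\Q$, and $[\UU]$ for $\UU(\Q)\backslash\UU(\A)$; similar notation is used for other groups.

Choose an orthogonal basis $e_1,\dots,e_d,e_0$ of $V_\R=\C^{d+1}$, in which $e_0$ has norm $-1$ and the other vectors have norm $1$.
Let $K_\infty=\U(d)\times\U(1)$.
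The weights of the diagonal torus on the basis vectors are $\ep_1,\dots,\ep_d,\ep_0$, and we write $\mathbf 1$ for their sum.
Weights for $\SU(d,1)$ are taken modulo $\mathbf1$.
The complexified tangent space $\fp$ of the ball $\cH$ has a basis of matrix units $X_j:e_0\mapsto e_j$ and $Y_j:e_j\mapsto e_0$, for $1\le j\le d$.
The dual basis is written $\xi_j,\bar\xi_j$, where the $\xi_j$ have type $(1,0)$.

\subsection{Quotient spaces and growth}

For a neat compact open subgroup $K_f\subset\UU(\A_f)$, let
\[
	S(K_f)=\UU(\Q)\backslash\cH\times\UU(\A_f)/K_f .
\]
This is a finite disjoint union of spaces $X_\Gamma$.
The identity component corresponds to the group $\UU(\Q)\cap K_f$, and these groups are cofinal among the congruence subgroups of $\G(\Q)$.

Write $V=ke\oplus V_0\oplus ke'$, where $e,e'$ is a hyperbolic pair and $V_0$ is positive definite.
For real $t>0$, let $a(t)\in\G(\R)$ act on the three summands by $t$, $1$ and $t^{-1}$.
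By reduction theory, there is a compact set $C\subset\UU(\A)$ such that the elements $a(t)c$ with $t\ge1$ and $c\in C$ cover $[\UU]$.
We shall write $F\ll t^\kappa$ if $t^{-\kappa}|F(a(t)c)|$ is bounded for such $t$ and $c$.
For a differential form, this refers to its pointwise norm.

A continuous function $F\ll t^\kappa$ on $[\UU]$ is integrable if $\kappa<2d$.
By Langlands' criterion \cite[I.4.11]{MW}, a square-integrable automorphic form $f$ satisfies
\begin{equation}
\label{eq:L2}
	f\ll t^{d-\epsilon}\quad\text{for some }\epsilon>0.
\end{equation}

Let $\tilde X$ be the smooth toroidal compactification of $X=X_\Gamma$.
Near a cusp, the differentials of the coordinates on the boundary abelian variety are $\ll t$, and the differential of the normal coordinate decreases rapidly.
Hence every smooth $2$-form on $\tilde X$ is $\ll t^2$.

\subsection{Cohomology groups}

Let $M$ be an irreducible representation of $\G$, extended to $\UU$; the trivial representation is extended trivially.
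We write $H^\bullet(S,M)$ for the direct limit of the groups $H^\bullet(S(K_f),M)$, and $\fH$ for the direct limit of the spaces of square-integrable harmonic $M$-valued $2$-forms.
A $2$-form will be regarded as a $K_\infty$-equivariant map from $\bigwedge^2\fp\otimes M^*$ to functions on $[\UU]$.
We shall need the following facts.

\begin{itemize}
\item
The space $\fH$ is an admissible unitary representation of $\UU(\A_f)$, and is therefore semi-simple.
It is equal to the second $L^2$-cohomology, and is computed by the discrete spectrum of $[\UU]$ (see \cite{BC}).

\item
The $L^2$-cohomology is the intersection cohomology of the Baily--Borel compactification \cite{zucker}, \cite{looijenga}.
The singularities are isolated, so the natural map $\fH\to H^2(S,M)$ is bijective for $d\ge3$.
For $d=2$ it is injective, and its image is the inner cohomology.
We identify $\fH$ with its image.

\item
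There is an orthogonal decomposition
\[
	\fH=\fH_0\oplus\fH^{2,0}\oplus\fH^{1,1}\oplus\fH^{0,2},
\]
where $\fH^{p,q}$ consists of the primitive forms of type $(p,q)$.
If $M=\C$ then $\fH_0$ consists of the locally constant multiples of the K\"ahler form $\omega$, and otherwise $\fH_0=0$.
By strong approximation, $\fH_0$ is the sum of the one-dimensional subrepresentations of $\fH$.

\item
By \cite{VZ}, if $\fH^{2,0}$ or $\fH^{1,1}$ is non-zero, then as a representation of $\G$, the space $M^*$ is generated by a vector $v\in A^*\otimes B^*$ of the following form.
\[
\begin{array}{c|c|c}
(p,q)&(2,0)&(1,1)\\ \hline
 &a\ge b\ge0&a,b\ge0\\
A^*,\ B^*&\Sym^aV_\R,\ \Sym^bV_\R&\Sym^aV_\R,\ \Sym^bV_\R^*\\
v&(e_1\otimes1)^{a-b}(e_1\otimes e_2-e_2\otimes e_1)^b&e_1^a\otimes(e_d^*)^b\\
u&(X_1\wedge X_2)\otimes v&(X_1\wedge Y_d)\otimes v\\
\mu&(a+1)\ep_1+(b+1)\ep_2-2\ep_0&(a+1)\ep_1-(b+1)\ep_d
\end{array}
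\]
The table also defines a vector $u\in\bigwedge^2\fp\otimes M^*$, which is a highest weight vector for $K_\infty$ of weight $\mu$ modulo $\mathbf1$.
Only one irreducible unitary representation $\pi_\infty$ of $\U(d,1)$ contributes to $\fH^{p,q}$.
It contains the $K_\infty$-type generated by $u$ exactly once, and $\Hom_{K_\infty}(\bigwedge^2\fp\otimes M^*,\pi_\infty)$ is spanned by the orthogonal projection onto this type.

Consequently, each irreducible subrepresentation $\fN\subseteq\fH^{p,q}$ determines an irreducible space $\pi=\pi_\infty\otimes\pi_f$ of square-integrable automorphic forms, with $\pi_f\cong\fN$.
The highest weight vectors of weight $\mu$ in $\pi$ are the functions $\alpha(u)$ with $\alpha\in\fN$.

\item
Let $\fC\subseteq H^2(S,M)$ be the span of the classes $\beta_*(\phi\cup\psi)$, formed using arbitrary algebraic representations $A$ and $B$ of $\UU$.
If $M=\C$ then we allow only $A=B=\C$.
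This space is stable under $\UU(\A_f)$ and under multiplication by locally constant functions.
If $A$ and $B$ are irreducible, then a $\G$-equivariant map $A\otimes B\to M$ becomes $\UU$-equivariant after twisting $A$ by a power of the determinant.
Hence $\fC$ contains the corresponding products on an identity component, extended by zero.

\item
When $d=2$ we shall only use $M=\C$.
In this case every class coming from $H^2(\tilde X)$ is inner, because the link of a cusp is a circle bundle of non-zero degree over an elliptic curve.
Algebraic line bundles extend to $\tilde X$, and so do classes in $H^1(X)$ (see \cite[section 4]{hill cusps}).
Thus for every $d$, the space $\fH$ contains $\fC$ and the algebraic classes.
\end{itemize}

\begin{lemma}
\label{lem:pairing}
Let $\gamma\ll t^2$ be a smooth closed $2$-form whose class $[\gamma]$ lies in $\fH$.
Then $\langle[\gamma],\alpha\rangle=\langle\gamma,\alpha\rangle$ for all primitive $\alpha\in\fH$, where $\langle-,-\rangle$ is the integral of the pointwise inner product.
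In particular, if $\gamma$ has type $(p,q)$ then $[\gamma]\in\fH_0\oplus\fH^{p,q}$, and every algebraic class lies in $\fH_0\oplus\fH^{1,1}$.
\end{lemma}

\begin{proof}
If $d\ge3$ then $\gamma$ is square-integrable, and $[\gamma]$ is its harmonic projection.
If $d=2$ then the primitive forms belong to discrete series representations at infinity, so they are cuspidal by \cite{wallach}.
By \cite[section 5]{borel}, the closed form $*\bar\alpha$ is the sum of a closed form of compact support and the differential of a rapidly decreasing form.
The difference between $\gamma$ and its harmonic representative is exact and has moderate growth.
By Stokes' theorem, it pairs trivially with both summands.
For the last assertion, represent an algebraic class by a smooth $(1,1)$-form on $\tilde X$.
\end{proof}

\subsection{Theta functions}

Let $W$ be a non-degenerate skew-Hermitian space over $k$ of dimension $r\le2$, with unitary group $H$.
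Fix an additive character, a Hecke character $\chi$ of $k$ whose restriction to $\A^\times$ is the $r$-th power of the quadratic character of $k/\Q$, and a similar splitting character for $H$.
We obtain a Weil representation $\Omega$ of $\UU(\A)\times H(\A)$ on a Schwartz space, and theta functions $\theta(g,h;\varphi)$ on $[\UU]\times[H]$ (see \cite{HKS}, \cite{GQT}).
We omit $h$ when $h=1$.
The restriction to $\G(\A)$ does not depend on $\chi$.
If $W$ is the orthogonal sum of lines $W_1$ and $W_2$, then
\begin{equation}
\label{eq:product}
	\theta(g;\varphi_1\otimes\varphi_2)=\theta(g;\varphi_1)\,\theta(g;\varphi_2)\qquad(g\in\G(\A)).
\end{equation}

In the mixed model attached to the line $ke$, the element $a(t)$ sends $\varphi(x,y)$ to $t^r\varphi(tx,y)$, where $x\in W(\A)$.
Summing over rational points gives
\begin{equation}
\label{eq:theta growth}
	\theta(g;\varphi_\infty\otimes\varphi_f)\ll t^r .
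\end{equation}
For fixed $\varphi_f$, the implied constant is bounded by a continuous seminorm of $\varphi_\infty$.
The action of $H(\R)$ on the Schwartz space has moderate growth.
Hence the same bound holds for $\theta(g,h;\varphi)$, with a constant of moderate growth in $h$.

We shall use the Fock model of the dense subspace $\cF$ of the archimedean Schwartz space (see \cite{KV}, \cite{paul}).
A line $W$ has a sign $\delta=\pm1$, and both signs occur.
For a line we have $\cF=\C[z_1,\dots,z_d,w]$.
The group $K_\infty$ acts linearly on the variables, with weights $\delta\ep_j$ on $z_j$ and $-\delta\ep_0$ on $w$.
This action is twisted by a character of weight $-\delta\ep_0$ modulo $\mathbf1$.
If $\delta=1$ then, up to non-zero constants, $X_j$ acts as multiplication by $z_jw$ and $Y_j$ acts as $\partial^2/\partial z_j\partial w$.
If $\delta=-1$ then the roles of $X_j$ and $Y_j$ are exchanged.

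For $W=W_1\oplus W_2$ we have signs $\delta_1,\delta_2$ and variables $z_{ji},w_i$ with $i=1,2$.
If $\chi_\infty=1$, then the twisting character has weight exactly
\begin{equation}
\label{eq:vacuum}
	\tfrac12(\delta_1+\delta_2)(\ep_1+\dots+\ep_d-\ep_0).
\end{equation}
If $\delta_1=\delta_2$, then $H(\R)=\U(2)$ acts linearly on the index $i$, up to a character.
If $\delta_1\ne\delta_2$, then the complexified Lie algebra $\fh$ of $H(\R)$ contains operators of the form
\begin{equation}
\label{eq:raising}
	P+c\,\frac{\partial^2}{\partial w_1\partial w_2},
	\qquad
	w_1w_2+c'\sum_j\frac{\partial^2}{\partial z_{j1}\partial z_{j2}},
	\qquad\text{where }P=\sum_jz_{j1}z_{j2}.
\end{equation}

The following cochains are of the kind introduced by Kudla and Millson and, with coefficients, by Funke and Millson (see \cite{BMM}, \cite{FM}).
For a line $W$ and an integer $a\ge0$, put
\[
	\kappa_a=\Big(\sum_{j=1}^dz_je_j^*\Big)^a\sum_{j=1}^dz_j\xi_j\quad(\delta=1),
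	\qquad
	\kappa_a=\Big(\sum_{j=1}^dz_je_j\Big)^a\sum_{j=1}^dz_j\bar\xi_j\quad(\delta=-1).
\]
These are relative Lie algebra $1$-cochains for $\SU(d,1)$, with values in $\cF\otimes\Sym^aV_\R^*$ and $\cF\otimes\Sym^aV_\R$ respectively.

\begin{lemma}
\label{lem:closed}
For every $\varphi_f$, the expression $\theta(\kappa_a\otimes\varphi_f)$ defines a closed $1$-form on some congruence quotient $X_\Gamma$.
This form is $\ll t$, and it is non-zero for some $\varphi_f$.
\end{lemma}

\begin{proof}
By symmetry we may take $\delta=1$.
The differential is $\sum_l(\xi_l\wedge X_l+\bar\xi_l\wedge Y_l)$.
Each $Y_l$ kills $\kappa_a$, since neither $w$ nor $e_0^*$ appears in $\kappa_a$.
We also have $X_l\kappa_a=z_lR\sum_jz_j\xi_j$ for an element $R$ independent of $l$.
As the exterior square of $\sum_jz_j\xi_j$ is zero, $\kappa_a$ is closed.
The bound is \eqref{eq:theta growth}.

Finally, a non-zero Schwartz function $\varphi_\infty$ is non-zero at some rational point $x$.
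Let $\varphi_f$ run through the characteristic functions of a shrinking basis of neighbourhoods of $x$.
Then $\theta(1;\varphi_\infty\otimes\varphi_f)$ tends to $\varphi_\infty(x)$, and so is eventually non-zero.
\end{proof}

The next lemma uses the semi-simplicity argument of \cite{hill cusps}, with $\fH$ in place of the inner cohomology.

\begin{lemma}
\label{lem:omega}
We have $\fH_0\subseteq\fC$.
\end{lemma}

\begin{proof}
We may assume that $M=\C$.
On some identity component there is a non-zero closed $(1,0)$-form $\phi$ such that $i\phi\wedge\bar\phi$ is square-integrable.
For $d\ge3$ this follows from Lemma \ref{lem:closed}, and for $d=2$ we take a cusp form, which exists by \cite[Theorem 1]{hill picard}.
Extend $\phi$ by zero.
The class of $i\phi\wedge\bar\phi$ lies in $\fC$, and has positive inner product with $\omega$.
Its projection to $\fH_0$ is therefore a non-zero multiple of $\omega$ on one component, and is zero on the others.
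This projection lies in $\fC$, because $\fH_0$ is a sum of isotypic components of $\fH$.
Translating it and multiplying by locally constant functions, we obtain all of $\fH_0$.
\end{proof}

\section{A pole of the standard $L$-function}

In this section and the next, $\fN$ is an irreducible subrepresentation of $\fH^{p,q}$, and $\pi$ is the corresponding automorphic representation.
We assume that we are in one of the following cases:
\begin{enumerate}
\item[(a)] $d\ge4$, and $(p,q)$ is $(2,0)$ or $(1,1)$;
\item[(b)] $d\le3$, $M=\C$, $(p,q)=(1,1)$, and $\fN$ is isomorphic to a subrepresentation of the space of algebraic classes.
\end{enumerate}
By strong approximation, $\pi$ has no non-zero vector fixed by $\G(\A_f)$, or even by $\G(\Q_\ell)$ for a prime $\ell$ which splits in $k$.

Extend $M$ to the similitude group $\GU(V)$, trivially if $M=\C$.
For a cofinal set of levels, $S(K_f)$ is a union of components of a Shimura variety for $\GU(V)$, whose reflex field is $k$.
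Classes may be extended by zero.
Hence $\pi_f$ is a quotient of the restriction of an irreducible representation $\tilde\pi_f$ of $\GU(V)(\A_f)$ which occurs in the intersection cohomology $IH^2$ of these Shimura varieties.
In case (b), we may take $\tilde\pi_f$ to occur among the algebraic classes.
We fix an isomorphism $\bar\Q_\ell\cong\C$, and use the following known results.

\begin{itemize}
\item
\emph{Base change} (\cite[Theorem A.1]{shin} and \cite{MW2}).
There is an isobaric automorphic representation
\[
	\Pi=\tau_1[m_1]\boxplus\dots\boxplus\tau_l[m_l]
\]
of $\GL_{d+1}(\A_k)$, which is the base change of $\pi$ at almost all primes.
Here $\tau_i$ is a conjugate self-dual unitary cuspidal representation of $\GL_{n_i}(\A_k)$, and $\tau[m]$ is the sum of the twists $\tau|\cdot|^j$ for $j=\frac{m-1}2,\frac{m-3}2,\dots,\frac{1-m}2$.
If $M=\C$, then $\Pi_\infty$ has the infinitesimal character $(\frac d2,\dots,-\frac d2)$ of the trivial representation.

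\item
\emph{The congruence relation and purity} (\cite{wedhorn}; see also \cite[Chapter 7]{morel}).
Let $\mathsf w$ be the weight of the local system $M$.
There is a Hecke character $\lambda$ with $|\lambda(v)|=Nv^{\mathsf w/2}$, of finite order if $M=\C$, with the following property.
For almost all primes $v$ of $k$ of degree one, every eigenvalue of geometric Frobenius on the $\tilde\pi_f$-part of $IH^2$ has the form
\begin{equation}
\label{eq:frobenius}
	Nv^{d/2}\,\lambda(v)\,x,\qquad x\text{ a Satake parameter of }\Pi_v,
\end{equation}
and has absolute value $Nv^{1+\mathsf w/2}$.
(With the opposite sign convention one reads $\Pi^\vee$ for $\Pi$. This does not affect Lemma \ref{lem:shape}.)

\item
\emph{Galois representations} (class field theory, and \cite{CH} applied to a twist of $\tau_i$).
Suppose that $M=\C$ and $n_i\le2$.
To each summand $\tau_i|\cdot|^j$ of $\Pi$ there is attached a semi-simple $\ell$-adic representation of $\Gal(\bar k/k)$, which is Hodge--Tate with distinct weights.
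At almost all $v$, its Frobenius eigenvalues are the Satake parameters of that summand multiplied by $Nv^{d/2-1}$.

\item
\emph{Picard modular surfaces} (\cite{BR}).
If $d=2$, $M=\C$ and $\Pi$ is cuspidal, then the $\tilde\pi_f$-part of $IH^2$ contains no non-zero Tate class over any number field.
\end{itemize}

\begin{lemma}
\label{lem:shape}
We have $\Pi=\chi[d-1]\boxplus\Pi'$, where $\chi$ is a conjugate self-dual Hecke character and $\Pi'$ has rank $2$.
In case (b), $\chi$ may be chosen of finite order.
\end{lemma}

\begin{proof}
By \eqref{eq:frobenius} and purity, some summand $\tau_i|\cdot|^j$ has a Satake parameter of absolute value $Nv^{1-d/2}$.
The Satake parameters of $\tau_i$ have absolute values strictly between $Nv^{-1/2}$ and $Nv^{1/2}$ by \cite{JS}.
Since $2j$ is an integer, it follows that $j=\frac{d-2}2$.
Therefore $m_i$ is $d-1$ or $d+1$.
If $m_i=d+1$, then $\pi$ is one-dimensional at almost all split primes, which is impossible.
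Hence $m_i=d-1$.
In case (a), the inequality $n_i(d-1)\le d+1$ forces $n_i=1$, as required.

Now consider case (b).
All the $n_i$ are at most $2$: for $d=3$ this follows from the previous paragraph, and for $d=2$ it follows from \cite{BR}.
Let $\rho$ be the sum of the Galois representations attached to the summands of $\Pi$.
Fix a level at which $\tilde\pi_f$ has fixed vectors.
Choose an open normal subgroup $G_0$ of $\Gal(\bar k/k)$ which kills $\lambda$, which acts on the algebraic classes of that level as on $\bar\Q_\ell(-1)$, and such that the Zariski closure of $\rho(G_0)$ is connected.

By \eqref{eq:frobenius} and the Chebotarev density theorem, $\det(\rho(g)-1)=0$ for all $g\in G_0$.
A connected algebraic group is irreducible, so the same identity holds for the representation $\rho'$ attached to a single summand $\tau_i|\cdot|^j$.

Suppose that $n_i=2$.
Comparing traces, we find that $\rho'\cong1\oplus\det\rho'$ on $G_0$.
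The Hodge--Tate weights are distinct, so the $G_0$-invariants form a line, and this line is stable under $\Gal(\bar k/k)$.
Thus $\rho'$ is a sum of two Hodge--Tate characters, which come from Hecke characters.
By \cite{JS}, this contradicts the cuspidality of $\tau_i$.

Hence $\rho'$ is a character of finite order.
This means that $\chi=\tau_i$ has finite order and $j=\frac{d-2}2$.
As before, we conclude that $m_i=d-1$.
\end{proof}

\begin{proposition}
\label{prop:pole}
For every sufficiently large finite set $T$ of places, $L^T(s,\Pi^\vee\otimes\chi)$ has a pole at $s=\frac d2$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:shape},
\[
	L^T(s,\Pi^\vee\otimes\chi)=L^T(s,\Pi'^\vee\otimes\chi)\prod_{j=0}^{d-2}\zeta^T_k\big(s+1-\tfrac d2+j\big).
\]
The product of zeta functions has a pole at $\frac d2$.
The partial $L$-function of a unitary cuspidal representation has no zeros for real $s\ge1$ (see \cite{JS}, \cite{JS2}).
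Therefore the first factor does not vanish at $\frac d2$, unless perhaps $d=2$ and $\Pi'=\chi'[2]$.
However, when $d=2$ the character $\chi$ has finite order, so $\Pi'$ has infinitesimal character $(1,-1)$.
The two entries for $\chi'[2]$ differ by $1$, so this case does not arise.
\end{proof}

\section{Non-vanishing of a theta integral}

We keep the notation of section 4. Our aim is to prove the following.

\begin{proposition}
\label{prop:theta}
The character $\chi$ is trivial on $\A^\times$.
There exist a two-dimensional space $W$, a Schwartz function $\varphi$ and a form $f\in\pi$ such that
\[
	\int_{[\UU]}\theta(g;\varphi)\overline{f(g)}\,dg\ne0,
\]
where the theta function is formed using $\chi$.
\end{proposition}

The integral converges absolutely, by \eqref{eq:L2} and \eqref{eq:theta growth}.
For cusp forms, this kind of statement is well known (see \cite{KR}, \cite[section 11]{BMM}).
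We first recall the ingredients.

Let $\DD$ be the unitary group of $V\oplus(-V)$, with its embedding $\iota:\UU\times\UU\to\DD$.
Let $P_\Delta$ be the stabilizer of the diagonal, so that $P_\Delta\backslash\DD$ is the variety of maximal isotropic subspaces.
The graphs of isometries form an open orbit of $\UU\times\UU$, on which $\iota(\UU,1)$ acts simply transitively.
We consider standard sections $\Phi_s$, finite under a maximal compact subgroup containing $\iota(K_\infty,K_\infty)$, which transform under $P_\Delta(\A)$ by $\chi(\det)|\det|_k^{s+(d+1)/2}$.
Here the determinant is taken on the diagonal.
Let $E(x,s)$ be the Eisenstein series of $\Phi_s$, and put $s_0=\frac{d-1}2$.

\begin{itemize}
\item
\emph{The doubling integral} (\cite{li}, \cite{LR}).
For factorizable data unramified outside $T$, and for $\Re s$ large,
\begin{equation}
\label{eq:zeta}
	\int_{\UU(\A)}\Phi_s(\iota(g,1))\,\langle g\bar f,\bar f'\rangle\,dg
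	=\frac{L^T(s+\frac12,\Pi^\vee\otimes\chi)}{b^T(s)}\prod_{v\in T}Z_v(s).
\end{equation}
Here $f,f'\in\pi$, and $b^T(s)$ is an Euler product which converges absolutely for $\Re s>0$.
The local integrals $Z_v$ are meromorphic, and the local data may be chosen so that $Z_v$ does not vanish at $s_0$.
These are statements about local matrix coefficients, so they do not require cuspidality.

\item
\emph{The regularized Siegel--Weil formula} (\cite{tan}, \cite{ichino}; see also \cite{GQT}).
In the region $\Re s>0$, the series $E(x,s)$ has finitely many poles, and they are simple.
If there is a pole at $s_0$, then $\chi$ is trivial on $\A^\times$, and the residue is a finite sum of functions
\begin{equation}
\label{eq:SW}
	\int_{[H]}\theta(x,h;\Omega(\nu)\varphi)\,dh .
\end{equation}
In each term, $H$ is the unitary group of a two-dimensional space $W$, the theta function is that of the pair $(\DD,H)$, and $\varphi$ is a Fock vector at infinity.
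The element $\nu$ is a Hecke operator of $H$ at one finite place, of total integral $1$, which makes the integrand rapidly decreasing.
It may be omitted if $W$ is anisotropic.
\end{itemize}

Choose $T$ to contain at least one finite prime, and choose the archimedean data so that $Z_\infty$ does not vanish at $s_0$.
At each finite $v\in T$, take $f_v=f'_v$, and let $K_v$ be a small compact open subgroup fixing this vector.
Take $\Phi_{s,v}$ to be supported on $P_\Delta(\Q_v)\iota(K_v,1)$ and equal to $1$ on $\iota(K_v,1)$.
Then $Z_v$ is a non-zero constant.
By Proposition \ref{prop:pole}, the function \eqref{eq:zeta} has a pole at $s_0$.

For this section, the only terms of the series $E(\iota(g_1,g_2),s)$ which can be non-zero are those in the open orbit.
This has the following consequence.

\begin{lemma}
\label{lem:E growth}
Let $D(s)$ be a polynomial which cancels the poles of $E$ in $\Re s>0$.
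For fixed $g_2$, we have
\[
	D(s)E(\iota(g_1,g_2),s)\ll t^{\,d+1-2\Re s}
\]
as a function of $g_1$, uniformly for $s$ in compact subsets of $\Re s>0$.
\end{lemma}

\begin{proof}
Let $Q\subset\DD$ be the stabilizer of the line through $(e,0)$.
The elements $\iota(a(t),1)$ lie in the split centre of a Levi factor of $Q$.
By \cite[I.2.10--12, IV.1.9]{MW}, the difference between $D(s)E$ and its constant term $D(s)E_Q$ decreases rapidly in $t$ at the points $\iota(a(t)c,g_2)$, locally uniformly in $s$.

The group $Q(\Q)$ has two orbits of maximal isotropic subspaces: those which contain $(e,0)$ and those which do not.
Accordingly $E_Q=E_1+E_2$ for $\Re s$ large.
By the usual calculation of the constant term, left translation by $\iota(a(t),1)$ multiplies $E_1$ by $t^{d+1+2s}$ and $E_2$ by $t^{d+1-2s}$.
The unipotent radical of $Q$ fixes each subspace in the first orbit, so $E_1$ is simply the corresponding part of the series $E$.
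None of these subspaces is a graph, and so $E_1$ vanishes on $\iota(\UU(\A),\UU(\A))$.
Hence
\[
	E_Q(\iota(a(t)c,g_2),s)=t^{d+1-2s}E_Q(\iota(c,g_2),s).
\]
This identity holds for all $s$ by analytic continuation, and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:residue}
The series $E$ has a pole at $s_0$. If $R$ is its residue, then
\[
	F(g_2)=\chi(\det g_2)^{-1}\int_{[\UU]}R(\iota(g_1,g_2))\overline{f(g_1)}\,dg_1
\]
is a non-zero element of $\bar\pi$.
\end{lemma}

\begin{proof}
Define $F_s$ by the same formula, with $E(-,s)$ in place of $R$.
By \eqref{eq:L2} and Lemma \ref{lem:E growth}, the integral for $D(s)F_s(g_2)$ converges absolutely and locally uniformly on an open half-plane containing $\Re s\ge\frac12$.
This half-plane contains $s_0$.

For $\Re s$ large, we unfold the sum over the open orbit and obtain
\[
	F_s(g_2)=\int_{\UU(\A)}\Phi_s(\iota(g,1))\,\overline{f(g_2g)}\,dg .
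\]
This is a vector in $\bar\pi$, whose level and $K_\infty$-types are bounded independently of $s$.
By admissibility, $F_s$ lies in a fixed finite-dimensional subspace of $\bar\pi$.
By analytic continuation, the same is true throughout the half-plane.
The inner product $\langle F_s,\bar f'\rangle$ is the function \eqref{eq:zeta}, so $F_s$ has a pole at $s_0$.
Therefore $E$ has a pole there.
This pole is simple, so $F$ is the residue of $F_s$, and is non-zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:theta}]
By Lemma \ref{lem:residue}, $\chi$ is trivial on $\A^\times$, and $R$ is a sum of terms \eqref{eq:SW}.
The Fock space for $V\oplus(-V)$ is the tensor product of those for $V$ and $-V$.
We may therefore assume that in each term
\[
	\theta(\iota(g_1,g_2),h;\varphi)=\theta(g_1,h;\varphi_1)\,\theta^-(g_2,h;\varphi_2),
\]
where $\theta^-$ is the theta function for $-V$.
Since $F$ is not fixed by $\G(\A_f)$, there are $g_2\in\UU(\A)$ and $g_0\in\G(\A_f)$ with $F(g_2g_0)\ne F(g_2)$.
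For each term, put
\[
	\vartheta(h)=\theta^-(g_2g_0,h;\varphi_2)-\theta^-(g_2,h;\varphi_2).
\]

We claim that $\vartheta$ is rapidly decreasing on $[H]$.
If $W$ is anisotropic then $[H]$ is compact, so suppose that $W$ is a hyperbolic plane.
The Weil representation may then be realized on functions on $V(\A)$, with $\G(\A)$ acting linearly, and with $\UU(\A)$ acting linearly up to a character.
The terms indexed by $0\in V$ in the two theta series cancel for every $h$.
The sum over the non-zero vectors decreases rapidly on a Siegel set of $H$, and this proves the claim.

The function $h\mapsto\theta(g_1,h;\varphi_1)\vartheta(h)$ is therefore integrable, and so the operator $\nu$ does not change its integral.
Hence
\[
	\chi(\det g_2)\big(F(g_2g_0)-F(g_2)\big)
	=\sum\int_{[\UU]}\int_{[H]}\theta(g_1,h;\varphi_1)\,\vartheta(h)\,\overline{f(g_1)}\,dh\,dg_1 .
\]
Each double integral converges absolutely, by \eqref{eq:L2} and the remark following \eqref{eq:theta growth}.
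The left hand side is non-zero, so for some term and some $h$, the integral over $g_1$ is non-zero.
The proposition follows, with the Schwartz function $\Omega(h)\varphi_1$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:cup}}

Let $\fN$, $\pi$ and $W$ be as in Proposition \ref{prop:theta}.
Write $W=W_1\oplus W_2$ as an orthogonal sum of lines over $k$, with signs $\delta_1\ge\delta_2$.
With $a$ and $b$ as in the table of section 3.2, define $\varphi_0\in\cF$ by
\[
	\varphi_0=
	\begin{cases}
	z_{11}^{a-b}(z_{11}z_{22}-z_{21}z_{12})^{b+1}&\text{if }(p,q)=(2,0),\\
	z_{11}^{a+1}z_{d2}^{b+1}&\text{if }(p,q)=(1,1).
	\end{cases}
\]

\begin{lemma}
\label{lem:fock}
Let $\varphi\in\cF$ be a non-zero highest weight vector for $K_\infty$, of the same weight as $u$.
Then $p$ of the signs $\delta_i$ are positive and $q$ are negative, and $\varphi$ lies in the $\fh$-module generated by $\varphi_0$.
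\end{lemma}

\begin{proof}
Let $r_+$ and $r_-$ be the numbers of positive and negative signs.
Let $\sum_{j=0}^d\nu_j\ep_j$ be the weight of $\varphi$ for the untwisted action on polynomials.
By Pieri's rule, at most $r_+$ of the numbers $\nu_1,\dots,\nu_d$ are positive, and at most $r_-$ are negative.
Moreover $\nu_0\le0$ if $r_-=0$, and $\nu_0\ge0$ if $r_+=0$.
Write $\mu=\sum\mu_j\ep_j$ as in the table.
Among $\mu_1,\dots,\mu_d$ there are $p$ positive entries, $q$ negative entries and $d-2$ zeros, and $\mu_0=q-p$.
Comparing weights modulo $\mathbf1$, we find an integer $c$ such that
\[
	\nu_j=\mu_j+c\quad(1\le j\le d),\qquad\nu_0=q-p+r_+-r_-+c .
\]

We claim that $c=0$.
Suppose first that $d\ge3$ and $c>0$.
Then $r_+\ge p+d-2$, and this is at least $2$ in both cases (a) and (b).
Hence $r_-=0$ and $\nu_0=q-p+2+c>0$, which is a contradiction.
The possibility $c<0$ is excluded in the same way.
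If $d=2$ then $M=\C$ and $\chi_\infty=1$, so \eqref{eq:vacuum} shows that $c=\frac12(r_--r_+)$.
If $r_-=0$ then $\nu_2=-2$, and if $r_+=0$ then $\nu_1=2$.
Neither is possible, so again $c=0$.

It follows that $(r_+,r_-)=(p,q)$ and $\nu_0=0$.
If $(p,q)=(2,0)$, then $\varphi$ does not involve $w_1$ or $w_2$.
By $(\GL_d,\GL_2)$ duality, the highest weight vectors of the given weight in $\C[z_{ji}]$ form an irreducible $\fh$-module, and this module contains $\varphi_0$.

If $(p,q)=(1,1)$, then by the theory of spherical harmonics, the highest weight vectors of the given weight form the space $\C[P,w_1w_2]\varphi_0$.
The operators \eqref{eq:raising} preserve this space.
Up to terms of lower degree, they act as multiplication by $P$ and by $w_1w_2$.
By induction on the degree, $\varphi_0$ generates the whole space.
\end{proof}

\begin{lemma}
\label{lem:existence}
There is a class in $\fC\cap\fH^{p,q}$ which is not orthogonal to $\fN$.
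\end{lemma}

\begin{proof}
Write $I(\varphi,f)$ for the integral in Proposition \ref{prop:theta}.
Let $\mathcal K$ be the space of archimedean Schwartz functions $\varphi_\infty$ such that $I(\varphi_\infty\otimes\varphi_f,f)=0$ for all $\varphi_f$ and all $f\in\pi$.
It is a proper subspace, and it is closed by \eqref{eq:theta growth}.
It is stable under $H(\Q)$, because $\theta(g;\Omega(h)\varphi)=\theta(g;\varphi)$ for rational $h$.
Since $H(\Q)$ is dense in $H(\R)$, the space $\mathcal K$ is stable under $H(\R)$, and hence under $\fh$.

As $\cF$ is dense, $I$ remains non-zero when $\varphi_\infty$ is restricted to $\cF$.
The pairing $I$ is invariant and $\pi$ is irreducible, so every non-zero vector $\alpha(u)$ pairs non-trivially with some $\varphi\otimes\varphi_f$, where $\varphi\in\cF$.
By Schur orthogonality, we may take $\varphi$ as in Lemma \ref{lem:fock}.
Since $\varphi\notin\mathcal K$, that lemma shows that $\varphi_0\notin\mathcal K$.
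Using Schur orthogonality again, we obtain $\varphi_f$ and $\alpha\in\fN$ such that $I(\varphi_0\otimes\varphi_f,\alpha(u))\ne0$.

The group $\UU(\A)$ is generated by $\G(\A)$, $\UU(\A_f)$ and the centre of $\UU(\R)$.
We integrate first over $[\G]$.
After translating $\varphi_f$ and $\alpha$ by an element of $\UU(\A_f)$, we have
\begin{equation}
\label{eq:nonzero}
	\int_{[\G]}\theta(g;\varphi_0\otimes\varphi_f)\,\overline{\alpha(u)(g)}\,dg\ne0 .
\end{equation}
By linearity, we may assume that $\varphi_f=\varphi_{f,1}\otimes\varphi_{f,2}$, with factors belonging to $W_1$ and $W_2$.

Let $\phi=\theta(\kappa_a\otimes\varphi_{f,1})$ and $\psi=\theta(\kappa_b\otimes\varphi_{f,2})$ be the closed $1$-forms of Lemma \ref{lem:closed}.
In view of the signs found in Lemma \ref{lem:fock}, they take values in the representations $A$ and $B$ of the table.
Let $\beta:A\otimes B\to M$ be dual to the inclusion of $M^*$.
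Let $\gamma$ be the form $\beta_*(\phi\wedge\psi)$ on the identity component at a sufficiently deep level, extended by zero.
Then $\gamma$ is closed of type $(p,q)$, we have $\gamma\ll t^2$, and $[\gamma]\in\fC$.

The value of $\kappa_a\wedge\kappa_b$ on $u$ is a non-zero multiple of $\varphi_0$.
By \eqref{eq:product}, the restriction of $\gamma(u)$ to $[\G]$ is the same multiple of $\theta(\varphi_0\otimes\varphi_f)$.
The form $\alpha$ factors through the projection onto the $K_\infty$-type generated by $u$.
Therefore $\langle\gamma,\alpha\rangle$ is a non-zero multiple of \eqref{eq:nonzero}.
By Lemma \ref{lem:pairing}, we have $[\gamma]\in\fH_0\oplus\fH^{p,q}$ and $\langle[\gamma],\alpha\rangle\ne0$.
By Lemma \ref{lem:omega}, the component of $[\gamma]$ in $\fH^{p,q}$ also lies in $\fC$, and this is the required class.
\end{proof}

\begin{proof}[Proof of \autoref{thm:cup}]
We may assume that $M$ is irreducible and that $X_\Gamma$ is the identity component of some $S(K_f)$.
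It is enough to show that the extension of $\sigma$ by zero lies in $\fC$.

Suppose that $d\ge4$, and let $(p,q)$ be $(2,0)$ or $(1,1)$.
By Lemma \ref{lem:existence}, the orthogonal complement of $\fC\cap\fH^{p,q}$ in $\fH^{p,q}$ has no irreducible subrepresentation.
Hence $\fH^{p,q}\subseteq\fC$.
Applying this to the complex conjugate of $M$, we also have $\fH^{0,2}\subseteq\fC$.
Together with Lemma \ref{lem:omega}, this gives $\fC=\fH=H^2(S,M)$.

Now suppose that $d\le3$ and $M=\C$.
By Lemma \ref{lem:pairing}, the algebraic classes form a subrepresentation of $\fH_0\oplus\fH^{1,1}$.
If it is not contained in $\fC$, then by Lemma \ref{lem:omega} it has an irreducible summand inside $\fH^{1,1}$ which is not contained in $\fC$.
Project this summand to the orthogonal complement of $\fC\cap\fH^{1,1}$.
The image $\fN$ satisfies condition (b) of section 4, and this contradicts Lemma \ref{lem:existence}.
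\end{proof}

\begin{proof}[Proof of \autoref{thm:main}]
Apply \autoref{thm:cup} with $M=\Lambda\otimes\C$, and then apply Lemma \ref{lem:criterion}.
The group $\Gamma_\sigma$ is residually finite because it embeds in $\GL_N(\Z)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In part 1, the map $H^2(\Gamma,\Z)\to H^2(\Gamma,\Z/n\Z)$ is surjective, so every central extension by $\Z/n\Z$ has the form $\Gamma_\sigma^{(n)}$.

In part 2, let $\sigma$ be the Chern class of the bundle.
Since $\Gamma_\sigma^{(n)}$ is residually finite, it has a subgroup of finite index which meets $\Z/n\Z$ trivially.
Thus $\sigma$ vanishes modulo $n$ on a finite \'etale cover, and the Kummer sequence provides an $n$-th root there.

In part 3, residual finiteness depends only on the commensurability class, so we may work with a neat congruence subgroup.
The complex class of the extension $\tilde\Gamma$ is a multiple of the Chern class of the canonical bundle (see \cite[section 3.2]{hill cusps}).
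It is therefore algebraic, and \autoref{thm:main} applies.
\end{proof}

\end{document}
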